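\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sA}{\mathbb{A}}
\newcommand{\sB}{\mathbb{B}}
\newcommand{\sC}{\mathbb{C}}
\newcommand{\sS}{\mathbb{S}}
\newcommand{\sT}{\mathbb{T}}
\newcommand{\sU}{\mathbb{U}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\proj}{\mathscr{P}}
\newcommand{\Spl}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\csp}{CSP}
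\DeclareMathOperator{\pcsp}{PCSP}

\begin{document}

\title[When global symmetries are enough]{When global symmetries are enough: a height 1 criterion for infinite-domain Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bodirsky--Pinsker conjecture predicts that a first-order reduct of a finitely bounded homogeneous structure has a tractable constraint satisfaction problem (CSP) whenever its polymorphisms satisfy non-trivial height~1 identities on every finite set. We prove that such local identities always imply global ones, so that topology can be removed from this formulation of the conjecture. For each $r\geq 2$ we give one explicit system of $2r+4$ height~1 identities in three variables. A first-order reduct of a homogeneous structure with finitely many relations, all of arity at most $r$, satisfies this system if and only if it does not pp-construct the graph $K_3$. No Ramsey expansion is assumed. We also show that the dissected weak near-unanimity identities, which had been proposed as a criterion, fail for a tractable template in the range of the conjecture. Finally, we deduce that the layered hardness criterion for promise CSPs cannot produce a counterexample to the conjecture.
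\end{abstract}

\maketitle

\section{Introduction}

\subsection{Constraint Satisfaction Problems}
A relational structure $\sA$ in a finite signature, called a \emph{template}, defines the problem $\csp(\sA)$ of recognising the finite structures that have a homomorphism to $\sA$. The complexity of this problem is studied through the \emph{polymorphisms} of $\sA$, the homomorphisms from its finite powers to $\sA$. They form a clone $\Pol(\sA)$. What matters most are the equations between polymorphisms that have exactly one function symbol on each side. These are the \emph{height~1 identities}, or \emph{h1~identities}. A set of them is \emph{non-trivial} if projections cannot satisfy it.

\subsubsection{Finite templates}
Bulatov~\cite{Bul} and Zhuk~\cite{Zhu} proved that the CSP of a finite template is in P if its polymorphisms satisfy a non-trivial set of h1~identities. Otherwise it is NP-complete. By~\cite{Sig,BOP}, it suffices to test the single \emph{Siggers identity}
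\[
  s(x,y,x,z,y,z)=s(y,x,z,x,z,y).
\]

\subsubsection{Infinite templates}
Bodirsky and Pinsker conjectured that the dichotomy extends to a large class of infinite templates, see~\cite{BPP}. We use the formulation of~\cite{BOP}, which is equivalent to the original one by~\cite{BKOPP}. Say that $\sA$ satisfies non-trivial h1~identities \emph{locally} if for each finite subset $F$ of its domain, some polymorphisms satisfy a non-trivial set of h1~identities when the variables range over $F$. The set of identities may depend on $F$.

\begin{conjecture}\label{conj}
Let the template $\sA$ be a first-order reduct of a finitely bounded homogeneous structure. If $\sA$ satisfies non-trivial h1~identities locally, then $\csp(\sA)$ is in P.
\end{conjecture}

All other templates in this range pp-construct the complete graph $K_3$, and their CSPs are NP-complete~\cite{BOP}.

\subsection{Local and global symmetry}\label{sub:questions}
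A structure satisfies no non-trivial h1~identities \emph{globally}, that is, on its whole domain, exactly when its polymorphism clone has a \emph{minion homomorphism} to the clone $\proj$ of projections. It fails to satisfy them locally exactly when there is a \emph{uniformly continuous} such homomorphism. The border in Conjecture~\ref{conj} therefore refers to a topology, and it names no particular identities. This leads to three questions, which we number as in the article of Gillibert, Jonu\v{s}as, Kompatscher, Mottet, and Pinsker~\cite[Section~1.2]{GJKMP}.
\begin{enumerate}[label=(\arabic*)]
  \item Must a minion homomorphism $\Pol(\sA)\to\proj$ be uniformly continuous?
  \item If there is a minion homomorphism $\Pol(\sA)\to\proj$, must there be a uniformly continuous one? Equivalently, do non-trivial local h1~identities imply non-trivial global ones?
  \item Can the local condition be replaced by a fixed set of h1~identities, or at least by an explicit family of such sets?
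\end{enumerate}
Questions (2) and (3) go back to~\cite{BOP,BP}, see also~\cite{BMOOPW}. Question~(2) decides whether the conjectured border can be read off from the h1~identities of the template. Its status under the hypotheses of Conjecture~\ref{conj} is singled out in~\cite{GJKMP} as a main problem of the field.

\subsection{Earlier work}
For $\omega$-categorical model-complete cores, Barto and Pinsker~\cite{BP} showed that non-trivial local h1~identities imply the \emph{pseudo-Siggers identity}. It arises from the Siggers identity by applying a unary function to each side, and so it is not of height~1. The converse holds if the number of orbits of $n$-tuples grows less than doubly exponentially~\cite{BKOPP}.

For h1~identities themselves, the general results have been negative. Bodirsky, Mottet, Ol\v{s}\'ak, Opr\v{s}al, Pinsker, and Willard~\cite{BMOOPW} proved that no single set works for the entire range of Conjecture~\ref{conj}. They also gave an $\omega$-categorical counterexample to~(2) with less than doubly exponential orbit growth, and in~\cite{GJKMP} this example was encoded in a finite signature. Both counterexamples lie outside the range of the conjecture. As a candidate for the family in~(3), the authors of~\cite{GJKMP} proposed the \emph{dissected weak near-unanimity identities}, which had been verified for several classes of templates in~\cite{BKOPP}.

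Recently, Karl and Pinsker~\cite{KP} proved the analogue of~(1) for \emph{clone} homomorphisms, for first-order reducts of homogeneous Ramsey structures in a finite relational signature. Their argument uses the preservation of nested terms, which is not available for minion homomorphisms.

\subsection{Results}
We settle all three questions for the range of Conjecture~\ref{conj}. The conjecture itself remains open: we identify its border, but give no algorithm.

Call a structure \emph{finitely homogeneous of arity at most $r$} if it is homogeneous and has finitely many relations, all of arity at most $r$. Every finitely bounded homogeneous structure is of this kind for some $r$.

\subsubsection{Local identities imply global identities}
For $k\geq 2$, the \emph{split Siggers identities} $\Spl_k$ use the variables $x_0,x_1,x_2$, indexed by $\mathbb Z_3$, and five function symbols $s,t_1,t_2,u_1,u_2$. They are
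\begin{align*}
  t_j\bigl(x_{a_i} : a\in\mathbb Z_3^k,\ a_1+\dots+a_k=0\bigr)&=u_j\bigl(x_{a_i} : a\in\mathbb Z_3^k\bigr)
  &&(1\leq i\leq k,\ j=1,2),\\
  u_1\bigl(x_{a_1+\dots+a_k} : a\in\mathbb Z_3^k\bigr)&=s(x_0,x_1,x_0,x_2,x_1,x_2),\\
  u_2\bigl(x_{a_1+\dots+a_k} : a\in\mathbb Z_3^k\bigr)&=s(x_1,x_0,x_2,x_0,x_2,x_1).
\end{align*}
Here the tuples $a$ are listed in a fixed order, so that $t_j$ has arity $3^{k-1}$ and $u_j$ has arity $3^k$.

\begin{theorem}\label{thm:main}
Let $r\geq 2$, and let $\sA$ be a first-order reduct of a finitely homogeneous structure of arity at most $r$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
  \item $\sA$ does not pp-construct $K_3$.
  \item $\sA$ satisfies non-trivial h1~identities locally.
  \item $\sA$ satisfies non-trivial h1~identities globally.
  \item $\sA$ satisfies $\Spl_{r+1}$ globally.
\end{enumerate}
In particular, if $\Pol(\sA)$ has a minion homomorphism to $\proj$, then it has a uniformly continuous one.
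\end{theorem}

This answers~(2) positively. It also provides the family asked for in~(3), and once $r$ is fixed, a single member of the family suffices. Neither finite boundedness nor a Ramsey expansion is needed. The index $r+1$ is optimal for every $r\geq 2$ (Proposition~\ref{prop:sharp}).

\begin{corollary}\label{cor:conj}
Let the template $\sA$ be a first-order reduct of a finitely bounded homogeneous structure of arity at most $r$, where $r\geq 2$. If $\sA$ does not satisfy $\Spl_{r+1}$, then $\csp(\sA)$ is NP-complete. Conjecture~\ref{conj} is equivalent to the assertion that $\csp(\sA)$ is in P whenever such an $\sA$ satisfies $\Spl_{r+1}$.
\end{corollary}

To prove Theorem~\ref{thm:main}, we compose a pseudo-Siggers polymorphism with itself and index the arguments of the result by a vector space over $\mathbb Z_3$. Linear forms on this space give ternary polymorphisms. We then find $r+1$ forms with non-zero sum which the structure cannot distinguish from $r+1$ forms with sum zero. Iterated pseudo-Siggers operations were used in~\cite{BKOPP}, together with a count of orbits. The fact that relations of bounded arity cannot detect a long linear dependence underlies Macpherson's theorem that finitely homogeneous structures interpret no infinite group~\cite{Mac}. We use it in the form of the argument of Chandra, Furst, and Lipton for multiparty communication~\cite{CFL}. In our combination of these ideas, the dimension of the space depends on the finite set under consideration, but the resulting identities do not.

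\subsubsection{Dissected weak near-unanimity identities}
Question~1.6 of~\cite{GJKMP} asks whether non-trivial local h1~identities imply local dissected weak near-unanimity identities when the orbit growth is less than doubly exponential. The answer is negative already in the range of Conjecture~\ref{conj}.

\begin{theorem}\label{thm:dwnu}
There is a template $\sU$, a first-order reduct of a finitely bounded homogeneous structure, which satisfies $\Spl_3$ and whose CSP is in P, but which has a two-element subset on which it satisfies no set of dissected weak near-unanimity identities.
\end{theorem}

A simple example shows that the answer to~(1) is also negative in this range (Proposition~\ref{prop:discont}). Hence Theorem~\ref{thm:main} is not an instance of automatic continuity.

\subsubsection{Hardness from promise problems}
Suppose that there are homomorphisms $\sS\to\sA'\to\sT$, where $\sS,\sT$ are finite templates and $\sA'$ is a pp-power of the template $\sA$. The promise problem $\pcsp(\sS,\sT)$ asks to distinguish inputs that map to $\sS$ from inputs that do not map to $\sT$, and it reduces to $\csp(\sA)$. Many promise problems are NP-hard without pp-constructing $K_3$, so they are a natural source of potential counterexamples to Conjecture~\ref{conj}.

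A standard criterion for such hardness is that the polymorphisms from $\sS$ to $\sT$ admit what we call a \emph{bounded selection} (Definition~\ref{def:selection}). The criterion comes from layered Label Cover~\cite{BBKO,BWZ,BK}. It covers, for example, the colouring of $2$-colourable $3$-uniform hypergraphs with any fixed number of colours~\cite{Wro}. Global identities allow us to exclude all counterexamples of this kind.

\begin{theorem}\label{thm:promise}
Let $\sA$ be a first-order reduct of a finitely homogeneous structure, let $\sA'$ be a pp-power of $\sA$, and suppose that there are homomorphisms $\sS\to\sA'\to\sT$. If $\Pol(\sS,\sT)$ has a bounded selection, then $\sA$ pp-constructs $K_3$.
\end{theorem}

Our proofs use the bound on the arity, and not merely the orbit growth that it implies. We leave the following open.

\begin{question}
Do non-trivial local h1~identities imply non-trivial global ones in every $\omega$-categorical structure with at most $2^{p(n)}$ orbits of $n$-tuples, for some polynomial $p$?
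\end{question}

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and states the results we rely on. Theorem~\ref{thm:main} and the optimality of its index are proved in Section~\ref{sec:main}. Section~\ref{sec:negative} contains the two negative answers, and Section~\ref{sec:promise} the proof of Theorem~\ref{thm:promise}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Structures and cores}
All structures are relational and at most countable. The domain of $\sA$ is $A$, and $[n]=\{1,\dots,n\}$. A structure is \emph{homogeneous} if all isomorphisms between its finite substructures extend to automorphisms. It is \emph{finitely bounded} if its signature is finite and the finite structures embedding into it are described by finitely many forbidden finite substructures. A \emph{first-order reduct} of $\sB$ is a structure on $B$ whose relations are definable in $\sB$ without parameters. A structure is \emph{$\omega$-categorical} if its automorphism group has finitely many orbits of $n$-tuples for each $n$. First-order reducts of finitely homogeneous structures are $\omega$-categorical.

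An $\omega$-categorical structure is a \emph{model-complete core} if each of its endomorphisms agrees with an automorphism on any given finite set. Every $\omega$-categorical structure is homomorphically equivalent to an $\omega$-categorical model-complete core, which is unique up to isomorphism~\cite{Bod}.

\subsection{Minors and star products}
We index the arguments of an operation by an arbitrary finite non-empty set. Thus an operation on $A$ with \emph{index set} $X$ is a map $f\colon A^X\to A$. For $\pi\colon X\to Y$, the \emph{minor} $f^\pi$ is the operation with index set $Y$ given by
\[
  f^\pi(a)=f(a\circ\pi)\qquad(a\in A^Y).
\]
We have $(f^\pi)^\rho=f^{\rho\circ\pi}$. If $f$ and $g$ have index sets $X$ and $Y$, their \emph{star product} $f*g$ has index set $X\times Y$ and is given by
\[
  (f*g)(a)=f\Bigl(\bigl(g(a(x,\cdot))\bigr)_{x\in X}\Bigr).
\]
This product is associative, and directly from the definitions,
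\begin{equation}\label{eq:star}
  (f*g)^{\pi\times\rho}=f^\pi*g^\rho .
\end{equation}
Every clone is closed under minors and star products.

\subsection{Identities and minion homomorphisms}
An h1~identity is an expression $f^\pi=g^\rho$, where $f,g$ are function symbols and $\pi,\rho$ have a common codomain $Y$, the set of variables. A structure \emph{satisfies} a set of h1~identities if its symbols can be interpreted by polymorphisms so that all the identities are true. It satisfies the set \emph{on $F$} if the two sides of each identity can be made to agree on $F^Y$. Choosing a projection amounts to choosing an element of the index set. So a set of h1~identities is trivial if and only if one can choose an index $\xi(f)$ for each symbol $f$ such that $\pi(\xi(f))=\rho(\xi(g))$ for each of its identities $f^\pi=g^\rho$.

Let $\proj$ be the clone of projections on $\{0,1\}$. A \emph{minion homomorphism} is a map $\xi$ which preserves index sets and satisfies $\xi(f^\pi)=\xi(f)^\pi$. Such maps preserve h1~identities. A minion homomorphism $\xi\colon\Pol(\sA)\to\proj$ is \emph{uniformly continuous} if there is a finite $F\subseteq A$ such that $\xi(f)$ depends only on the restriction of $f$ to arguments from $F$.

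The following compactness lemma is standard.

\begin{lemma}\label{lem:compact}
If an $\omega$-categorical structure $\sC$ satisfies one fixed finite set $\Sigma$ of h1~identities on every finite subset of its domain, then it satisfies $\Sigma$.
\end{lemma}

\begin{proof}
Write $C$ as the union of finite sets $F_1\subseteq F_2\subseteq\cdots$. Restricting to $F_n$ a family of polymorphisms which satisfies $\Sigma$ on $F_n$ gives a finite table of values. The group $\Aut(\sC)$ acts on these tables by composition from the outside, with finitely many orbits. Under restriction, the orbits form an infinite tree with finite levels, which has an infinite branch. Using automorphisms, choose representatives along this branch that extend one another. Their union is a family of polymorphisms satisfying $\Sigma$.
\end{proof}

\subsection{pp-constructions and pseudo-Siggers polymorphisms}
A \emph{pp-power} of $\sA$ is a structure on some $A^n$ whose relations are definable in $\sA$ using atomic formulas, conjunction, and existential quantification. The polymorphisms of $\sA$ act on it componentwise as polymorphisms. We say that $\sA$ \emph{pp-constructs} the structures that are homomorphically equivalent to its pp-powers.

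\begin{theorem}[{\cite{BOP}, see also \cite[Section~2]{BMOOPW}}]\label{thm:BOP}
For an $\omega$-categorical structure $\sA$, the following are equivalent: $\sA$ does not pp-construct $K_3$; there is no uniformly continuous minion homomorphism $\Pol(\sA)\to\proj$; and $\sA$ satisfies non-trivial h1~identities locally.
\end{theorem}

Throughout the article we put
\[
  Z=\mathbb Z_3,\qquad E=\{(a,b)\in Z^2 : a\neq b\},
\]
and we let $\eps_1,\eps_2\colon E\to Z$ be the coordinate maps. For a symbol $s$ with index set $E$, the Siggers identity reads $s^{\eps_1}=s^{\eps_2}$.

\begin{theorem}[\cite{BP}, together with~\cite{BOP}]\label{thm:BP}
Let $\sA$ be an $\omega$-categorical structure which does not pp-construct $K_3$. Then its model-complete core has a polymorphism $s$ with index set $E$ and endomorphisms $e_1,e_2$ such that $e_1\circ s^{\eps_1}=e_2\circ s^{\eps_2}$.
\end{theorem}

Let $\sC$ be a model-complete core. For operations $f,g$ on $C$ with the same index set $X$, write $f\sim g$ if for every finite $F\subseteq C$ there is $\alpha\in\Aut(\sC)$ with $\alpha\circ f=g$ on $F^X$. This is an equivalence relation with the following properties.
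\begin{enumerate}[label=(\roman*)]
  \item If $e$ is an endomorphism of $\sC$, then $e\circ f\sim f$.
  \item If $f\sim g$, then $f^\pi\sim g^\pi$ and $f*q\sim g*q$ for all $\pi$ and all operations $q$.
\end{enumerate}
For the last claim, apply the definition to the finite set of values that $q$ takes on arguments from $F$. By~(i), the operation in Theorem~\ref{thm:BP} satisfies $s^{\eps_1}\sim s^{\eps_2}$.

\subsection{The Hales--Jewett theorem}
Let $\Gamma$ be a finite alphabet. A \emph{line} in $\Gamma^N$ with \emph{active set} $W$, where $\emptyset\neq W\subseteq[N]$, is a family of words $(w^c)_{c\in\Gamma}$ which agree outside $W$ and satisfy $w^c_n=c$ for all $n\in W$.

\begin{theorem}[\cite{HJ}]\label{thm:HJ}
For every finite alphabet $\Gamma$ and every $M\geq1$ there is $N$ such that each colouring of $\Gamma^N$ with at most $M$ colours is constant on some line.
\end{theorem}

\section{Height 1 identities: from local to global}\label{sec:main}

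\subsection{Split Siggers identities}
We first restate the identities in the notation of minors. Let $\pi_1,\dots,\pi_k\colon Z^k\to Z$ be the coordinate maps, let $\sigma=\pi_1+\dots+\pi_k$, and let
\[
  H_k=\{a\in Z^k : \sigma(a)=0\}.
\]
We also write $\pi_i$ for the restriction of $\pi_i$ to $H_k$.

\begin{definition}
Let $s$ have index set $E$, let $t_1,t_2$ have index set $H_k$, and let $u_1,u_2$ have index set $Z^k$. The set $\Spl_k$ consists of the identities
\begin{align}
  t_j^{\pi_i}&=u_j^{\pi_i} &&(i\in[k],\ j\in[2]),\label{eq:shares}\\
  u_j^{\sigma}&=s^{\eps_j} &&(j\in[2]).\label{eq:sum}
\end{align}
\end{definition}

\begin{lemma}\label{lem:nontrivial}
The set $\Spl_k$ is non-trivial for every $k\geq 2$.
\end{lemma}

\begin{proof}
Suppose that it is satisfied when $t_j$, $u_j$, and $s$ are the projections with indices $a^j\in H_k$, $b^j\in Z^k$, and $(c_1,c_2)\in E$. By~\eqref{eq:shares} we have $a^j=b^j$. Then~\eqref{eq:sum} gives $c_j=\sigma(b^j)=0$ for both $j$, contrary to $c_1\neq c_2$.
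\end{proof}

\subsection{Orbits in the model-complete core}
We shall work in the model-complete core, which we cannot assume to be finitely homogeneous. The following weaker property is enough.

\begin{definition}
Let $\chi$ be a map from $C^r$ to a finite set, and let $J$ be finite. The \emph{pattern} of a tuple $c\in C^J$ is the map on $J^r$ given by
\[
  (j_1,\dots,j_r)\mapsto\chi(c_{j_1},\dots,c_{j_r}).
\]
A structure $\sC$ is \emph{$r$-determined} if $\chi$ can be chosen so that, for every finite $J$, tuples in $C^J$ with the same pattern lie in the same orbit of $\Aut(\sC)$.
\end{definition}

The map $\chi$ is not required to be invariant under $\Aut(\sC)$.

\begin{lemma}\label{lem:core}
Let $r\geq2$, and let $\sA$ be a first-order reduct of a finitely homogeneous structure $\sB$ of arity at most $r$. Then the model-complete core $\sC$ of $\sA$ is $r$-determined.
\end{lemma}

\begin{proof}
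Fix homomorphisms $\iota\colon\sC\to\sA$ and $\kappa\colon\sA\to\sC$. For $c\in C^r$, let $\chi(c)$ be the orbit of $\iota(c)$ under $\Aut(\sB)$.

Suppose that $c,d\in C^J$ have the same pattern. All relations of $\sB$, as well as equality, have arity at most $r$, so $\iota(c)$ and $\iota(d)$ satisfy the same atomic formulas in $\sB$. By homogeneity, $\gamma\iota(c)=\iota(d)$ for some $\gamma\in\Aut(\sB)\subseteq\Aut(\sA)$. Hence $\kappa\gamma\iota(c)=\kappa\iota(d)$. Both $\kappa\gamma\iota$ and $\kappa\iota$ are endomorphisms of $\sC$, so they send each finite tuple into its own orbit. Thus $c$ and $d$ lie in the same orbit.
\end{proof}

\subsection{Iterating a pseudo-Siggers polymorphism}
For $\emptyset\neq W\subseteq[N]$, define the linear form
\[
  \delta_W\colon Z^N\to Z,\qquad \delta_W(z)=\sum_{n\in W}z_n .
\]
We construct one polymorphism whose minors along all of these forms are sides of pseudo-Siggers identities.

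\begin{lemma}\label{lem:tower}
Let $\sC$ be a model-complete core with a polymorphism $s_0$ such that $s_0^{\eps_1}\sim s_0^{\eps_2}$, and let $N\geq1$. There is $f\in\Pol(\sC)$ with index set $Z^N$ such that for every non-empty $W\subseteq[N]$, some $s\in\Pol(\sC)$ with index set $E$ satisfies
\[
  s^{\eps_1}=f^{\delta_W}\qquad\text{and}\qquad s^{\eps_2}\sim f^{\delta_W}.
\]
\end{lemma}

\begin{proof}
Put $p_j=s_0^{\eps_j}$ for $j\in[2]$, and let $f=p_1*\dots*p_1$ with $N$ factors. Fix $W$, and write $\delta=\delta_W$ and $m=\min W$. For an operation $q$, let $f[q]$ be the product obtained by replacing the $m$-th factor of $f$ by $q$. Thus $f=f[p_1]$.

The polymorphism $f[s_0]$ has index set $Y=Z^{m-1}\times E\times Z^{N-m}$. Let $\hat\eps_j\colon Y\to Z^N$ apply $\eps_j$ in position $m$ and leave the other positions unchanged. By~\eqref{eq:star},
\[
  f[s_0]^{\hat\eps_j}=f[p_j].
\]
For each $y\in Y$, the tuples $\hat\eps_1(y)$ and $\hat\eps_2(y)$ differ in position $m$ and nowhere else. Since $m\in W$, the form $\delta$ takes different values on them. We can therefore define
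\[
  \eta\colon Y\to E,\qquad \eta(y)=\bigl(\delta(\hat\eps_1(y)),\,\delta(\hat\eps_2(y))\bigr),
\]
and set $s=f[s_0]^\eta$. From $\eps_j\circ\eta=\delta\circ\hat\eps_j$ we obtain $s^{\eps_j}=f[p_j]^\delta$. In particular, $s^{\eps_1}=f^\delta$.

It remains to show that $f[p_1]^\delta\sim f[p_2]^\delta$. The form $\delta$ does not depend on the first $m-1$ coordinates. Let $\delta'$ be the form it induces on the remaining ones. When $f[p_j]^\delta$ is evaluated, each of the outer $m-1$ factors receives three equal arguments. Hence
\[
  f[p_j]^\delta=e\circ\bigl(p_j*\underbrace{p_1*\dots*p_1}_{N-m}\bigr)^{\delta'},
\]
where $e$ is the $(m-1)$-fold iterate of the endomorphism $x\mapsto p_1(x,x,x)$. As $p_1\sim p_2$, properties (i) and (ii) of $\sim$ finish the proof.
\end{proof}

\subsection{Hiding a sum}
The next lemma is where the bound on the arity is used. It holds for arbitrary operations, so $N$ can be chosen before $f$.

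\begin{lemma}\label{lem:hide}
Let $\sC$ be $r$-determined, let $k=r+1$, and let $F\subseteq C$ be finite. There is $N\geq 1$ with the following property. For every operation $f$ on $C$ with index set $Z^N$, there are a non-empty set $W\subseteq[N]$, maps
\[
  K\colon Z^N\to H_k,\qquad L\colon Z^N\to Z^k,
\]
and $\beta\in\Aut(\sC)$ such that $\sigma\circ L=\delta_W$ and
\[
  \beta\circ f^{\pi_i\circ K}=f^{\pi_i\circ L}\quad\text{on }F^Z\qquad\text{for all }i\in[k].
\]
\end{lemma}

\begin{proof}
Let $\chi$ witness that $\sC$ is $r$-determined, and put $J=[k]\times F^Z$. Tuples in $C^J$ have only finitely many patterns, say $M$. Choose $N$ by Theorem~\ref{thm:HJ} for the alphabet $[k]$ and $M$ colours, and let $f$ be given.

To any map $G\colon Z^N\to Z^k$ we associate the tuple $\langle G\rangle\in C^J$ with entries
\[
  \langle G\rangle_{(i,x)}=f^{\pi_i\circ G}(x).
\]
The entry at $(i,x)$ depends on $G$ only through its $i$-th component $\pi_i\circ G$.

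Let $\be_1,\dots,\be_k$ be the standard basis of $Z^k$. For a word $w\in[k]^N$, define
\[
  K_w(z)=\sum_{n=1}^N z_n(\be_1-\be_{w_n}).
\]
All values of $K_w$ lie in $H_k$. Colour $w$ by the pattern of $\langle K_w\rangle$, and take a monochromatic line $w^1,\dots,w^k$ with active set $W$. For each $i\in[k]$,
\[
  K_{w^i}(z)+\delta_W(z)\,\be_i=\sum_{n=1}^N z_n\be_1-\sum_{n\notin W}z_n\be_{w^i_n}.
\]
The right-hand side does not depend on $i$, because the words agree outside $W$. Call it $L(z)$. Then $\sigma\circ L=\delta_W$, and $L$ agrees with $K_{w^i}$ in every component other than the $i$-th.

Put $K=K_{w^1}$. We claim that $\langle L\rangle$ and $\langle K\rangle$ have the same pattern. Consider any $r$ positions $(i_1,x_1),\dots,(i_r,x_r)\in J$. Since $k>r$, there is $i\in[k]\setminus\{i_1,\dots,i_r\}$. The tuples $\langle L\rangle$ and $\langle K_{w^i}\rangle$ have the same entries at these $r$ positions, so their patterns agree there. The pattern of $\langle K_{w^i}\rangle$ equals that of $\langle K\rangle$, because the line is monochromatic. This proves the claim.

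Consequently some $\beta\in\Aut(\sC)$ sends $\langle K\rangle$ to $\langle L\rangle$, which is the required equality.
\end{proof}

\subsection{The global identities}

\begin{proposition}\label{prop:core}
Let $\sC$ be an $r$-determined $\omega$-categorical model-complete core with a polymorphism $s_0$ such that $s_0^{\eps_1}\sim s_0^{\eps_2}$. Then $\sC$ satisfies $\Spl_{r+1}$.
\end{proposition}

\begin{proof}
Put $k=r+1$. By Lemma~\ref{lem:compact}, it suffices to satisfy $\Spl_k$ on an arbitrary finite set $F\subseteq C$.

Take $N$ from Lemma~\ref{lem:hide}, and then $f$ from Lemma~\ref{lem:tower}. Apply Lemma~\ref{lem:hide} to $f$ to obtain $W$, $K$, $L$, and $\beta$. For this $W$, Lemma~\ref{lem:tower} provides $s\in\Pol(\sC)$ and $\alpha\in\Aut(\sC)$ such that
\[
  s^{\eps_1}=f^{\delta_W}\qquad\text{and}\qquad s^{\eps_2}=\alpha\circ f^{\delta_W}\qquad\text{on }F^Z.
\]
Define the polymorphisms
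\[
  t_1=\beta\circ f^K,\qquad u_1=f^L,\qquad t_2=\alpha\circ t_1,\qquad u_2=\alpha\circ u_1 .
\]
The index set of $t_1,t_2$ is $H_k$, and that of $u_1,u_2$ is $Z^k$. On $F^Z$ we have
\[
  t_1^{\pi_i}=\beta\circ f^{\pi_i\circ K}=f^{\pi_i\circ L}=u_1^{\pi_i}
  \qquad\text{and}\qquad
  u_1^\sigma=f^{\sigma\circ L}=f^{\delta_W}=s^{\eps_1}.
\]
These are~\eqref{eq:shares} and~\eqref{eq:sum} for $j=1$. Applying $\alpha$ gives them for $j=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (d)$\Rightarrow$(c) is Lemma~\ref{lem:nontrivial}, (c)$\Rightarrow$(b) is immediate, and (b)$\Rightarrow$(a) is part of Theorem~\ref{thm:BOP}.

Assume~(a). Let $\sC$ be the model-complete core of $\sA$, with homomorphisms $\iota\colon\sC\to\sA$ and $\kappa\colon\sA\to\sC$. By Theorem~\ref{thm:BP} and Lemma~\ref{lem:core}, Proposition~\ref{prop:core} applies to $\sC$, so $\sC$ satisfies $\Spl_{r+1}$. Sending $f\in\Pol(\sC)$ to the operation $a\mapsto\iota(f(\kappa\circ a))$ defines a minion homomorphism $\Pol(\sC)\to\Pol(\sA)$. Hence $\sA$ satisfies $\Spl_{r+1}$, which is~(d).

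Finally, if $\Pol(\sA)$ has a minion homomorphism to $\proj$, then (c) fails. So (a) fails, and Theorem~\ref{thm:BOP} gives a uniformly continuous minion homomorphism to $\proj$.
\end{proof}

Corollary~\ref{cor:conj} follows, since the CSPs in the range of Conjecture~\ref{conj} are in NP, and are NP-hard when the template pp-constructs $K_3$~\cite{BOP}.

\subsection{The index is optimal}
Taking minors of $t_j$ and $u_j$ along $a\mapsto(a,0)$ shows that $\Spl_k$ implies $\Spl_{k+1}$. None of these implications can be reversed.

\begin{proposition}\label{prop:sharp}
For every $r\geq2$, some first-order reduct of a finitely bounded homogeneous structure of arity at most $r$ satisfies $\Spl_{r+1}$ but not $\Spl_r$.
\end{proposition}

\begin{proof}
Let $\sB=(B;R)$ be the Fra\"{\i}ss\'e limit of all finite structures with one $r$-ary relation. It is finitely bounded, and every countable structure in its signature embeds into it. Let $\sA=(B;R,B^r\setminus R,\neq,Q)$, where
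\[
  Q=\{(x_1,\dots,x_r,y,z) : R(x_1,\dots,x_r)\Rightarrow y=z\}.
\]
The endomorphisms of $\sA$ are the self-embeddings of $\sB$, so $\sA$ is a model-complete core. It is $r$-determined by Lemma~\ref{lem:core}. Any embedding $s_0\colon\sB^E\to\sB$ preserves all four relations of $\sA$. Both $s_0^{\eps_1}$ and $s_0^{\eps_2}$ embed $\sB^Z$ into $\sB$, so $s_0^{\eps_1}\sim s_0^{\eps_2}$ by homogeneity. By Proposition~\ref{prop:core}, $\sA$ satisfies $\Spl_{r+1}$.

Suppose that $s,t_1,t_2,u_1,u_2\in\Pol(\sA)$ satisfy $\Spl_r$. Identify $(Z;H_r)$ with a substructure of $\sB$, and let $x\in B^Z$ be the inclusion map. Fix $j\in[2]$, and put $g_i=t_j^{\pi_i}(x)=u_j^{\pi_i}(x)$. Applying $t_j$ to the tuples of $H_r$ gives $(g_1,\dots,g_r)\in R$. For each $a\in Z^r$, the tuple $(a_1,\dots,a_r,\sigma(a),0)$ lies in $Q$. Applying $u_j$ to these tuples and using~\eqref{eq:sum} gives
\[
  \bigl(g_1,\dots,g_r,\,s^{\eps_j}(x),\,s(0,\dots,0)\bigr)\in Q.
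\]
Thus $s^{\eps_1}(x)=s(0,\dots,0)=s^{\eps_2}(x)$. This is impossible, because $s$ preserves $\neq$.
\end{proof}

\section{Two negative answers}\label{sec:negative}

Both examples in this section are first-order reducts of
\[
  \sB_0=(\Q\times\{0,1\};\preceq,P),
\]
where $(p,a)\preceq(q,b)$ if and only if $p\leq q$, and $P=\Q\times\{1\}$. An isomorphism between finite substructures of $\sB_0$ preserves second coordinates and induces a finite partial automorphism of $(\Q;<)$, so $\sB_0$ is homogeneous. Its finite substructures are, up to isomorphism, the finite total preorders with a unary predicate on which no two distinct equivalent elements agree. Hence $\sB_0$ is finitely bounded.

\subsection{Dissected weak near-unanimity identities}
Let $n>k>1$. The \emph{$(n,k)$ dissected weak near-unanimity identities}~\cite{GJKMP} use binary symbols $g_1,\dots,g_n$ and a $k$-ary symbol $f_\psi$ for each injection $\psi\colon[k]\to[n]$. They state that
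\[
  f_\psi(x,\dots,x,y,x,\dots,x)=g_{\psi(i)}(x,y)
\]
for all $\psi$ and all $i\in[k]$, where $y$ stands in position $i$.

We combine two tractable templates which force opposite parities of $k$. The first is
\[
  \sU_1=(\Q;X),\qquad X=\{(a,b,c) : \text{exactly two of $a,b,c$ equal }\min(a,b,c)\}.
\]
Its CSP is in P by a theorem of Bodirsky and K\'ara~\cite{BKa}. The second, $\sU_2$, has domain $\{0,1\}$ and the relations $x+y+z\equiv0\pmod 2$ and $x=1$. Its CSP is solved by Gaussian elimination.

The parity obstruction in $\sU_1$ goes back to Bodirsky and Rydval~\cite{BR}, who used these identities to describe the temporal CSPs expressible in fixed-point logic. We include a proof, since we need the obstruction on a two-element set. Below, $\be_1,\dots,\be_k$ denote the unit vectors in $\{0,1\}^k$.

\begin{lemma}\label{lem:even}
Let $k\geq3$ be odd, and let $f$ be a $k$-ary polymorphism of $\sU_1$. Then the minimum of $f(\be_1),\dots,f(\be_k)$ is attained an even number of times.
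\end{lemma}

\begin{proof}
Consider first rationals $a_1,\dots,a_k,b_1,\dots,b_k$ with $b_1=a_1$ and $(b_{j-1},a_j,b_j)\in X$ for $2\leq j\leq k$, and put $m=\min_j a_j$. By induction, $b_j\geq m$ for all $j$. A triple in $X$ whose entries are at least $m$ has an even number of entries equal to $m$. Another induction therefore gives
\begin{equation}\label{eq:parity}
  b_k>m\quad\Longleftrightarrow\quad |\{j : a_j=m\}|\text{ is even}.
\end{equation}

Define $a\oplus b=\min(a,b)$ for $a\neq b$, and $a\oplus a=a+2$. Then $(a,b,a\oplus b)\in X$ for all $a,b$. Put $y_1=\be_1$ and $y_j=y_{j-1}\oplus\be_j$, computed componentwise. In each coordinate, exactly $k-1$ of the vectors $\be_j$ vanish, so all entries of $y_k$ are positive by~\eqref{eq:parity}. The first entries of $y_1,y_2,\dots$ are $1,0,2,0,2,\dots$, so the first entry of $y_k$ is $2$. Hence $y_k$ is strictly larger than $\be_1$ in every coordinate.

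Since $a<b$ is equivalent to $(a,a,b)\in X$, the operation $f$ preserves $<$. Thus $f(y_k)>f(\be_1)$. The lemma follows from~\eqref{eq:parity} with $a_j=f(\be_j)$ and $b_j=f(y_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dwnu}]
Let $\sU$ have domain $\Q\times\{0,1\}$. Its relations are the relation of $\sU_1$ and equality, imposed on first coordinates, together with the relations of $\sU_2$ and equality, imposed on second coordinates. This is a first-order reduct of $\sB_0$. Its polymorphisms are exactly the operations that act by a polymorphism of $\sU_1$ on first coordinates and by a polymorphism of $\sU_2$ on second coordinates. After contracting equalities, an instance of $\csp(\sU)$ splits into independent instances of $\csp(\sU_1)$ and $\csp(\sU_2)$. So $\csp(\sU)$ is in P.

Next we show that $\sU$ satisfies $\Spl_3$. The structure $\sU_1$ has the commutative polymorphism $\mathrm{mx}$ of~\cite{BKa}. To define it, take an order embedding $\theta$ of the lexicographically ordered set $\Q\times\{0,1\}$ into $\Q$, and put $\mathrm{mx}(a,b)=\theta(\min(a,b),0)$ for $a\neq b$ and $\mathrm{mx}(a,a)=\theta(a,1)$. The structure $\sU_2$ has the symmetric polymorphism $x+y+z \bmod 2$. Thus both satisfy non-trivial h1~identities. Both are first-order reducts of finitely homogeneous structures of arity at most $2$, so both satisfy $\Spl_3$ by Theorem~\ref{thm:main}. Hence so does $\sU$.

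Suppose now that $\sU$ satisfies the $(n,k)$ dissected weak near-unanimity identities on the set $\{(0,0),(1,1)\}$. Then $\sU_1$ and $\sU_2$ satisfy them on $\{0,1\}$. In either structure, put $c_i=g_i(0,1)$ for $i\in[k+1]$. Any $k$ entries of the list $c_1,\dots,c_{k+1}$ are the values of one polymorphism at $\be_1,\dots,\be_k$.

The polymorphisms of $\sU_2$ are additive modulo $2$ and send $(1,\dots,1)$ to $1$. So in $\sU_2$, any $k$ entries of the list have sum $1$ modulo $2$. It follows that all entries are equal and that $k$ is odd.

Lemma~\ref{lem:even} now applies in $\sU_1$: among any $k$ entries of the list, the minimum occurs an even number of times. As $k$ is odd, the entries are not all equal. Let $\mu$ be the multiplicity of the minimum in the whole list. Deleting a non-minimal entry shows that $\mu$ is even, and so $\mu\geq2$. Deleting a minimal entry then shows that $\mu-1$ is even, a contradiction.
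\end{proof}

\subsection{A discontinuous minion homomorphism}
The next example uses an ultrafilter in the same way as the construction of a discontinuous clone homomorphism in~\cite{BPP}.

\begin{proposition}\label{prop:discont}
Some template $\sA$ in the range of Conjecture~\ref{conj} has a minion homomorphism $\Pol(\sA)\to\proj$ which is not uniformly continuous.
\end{proposition}

\begin{proof}
Let $\sA$ be the first-order reduct of $\sB_0$ whose only relation consists of the triples $((q,a),(q,b),(q,c))$ in which exactly one of $a,b,c$ is $1$. For $q\in\Q$ and an $n$-ary $f\in\Pol(\sA)$, let $\xi_q(f)$ send $(a_1,\dots,a_n)$ to the second coordinate of $f((q,a_1),\dots,(q,a_n))$. This Boolean operation preserves the 1-in-3 relation, and is therefore a projection.

Fix a non-principal ultrafilter on $\Q$, and let $\xi(f)$ be the value that $\xi_q(f)$ takes on a set in the ultrafilter. Each $\xi_q$ is a minion homomorphism, and hence so is $\xi$. Given a finite $G\subseteq\Q$, let $f(x,y)=x$ if $x\in G\times\{0,1\}$, and $f(x,y)=y$ otherwise. This polymorphism agrees with the first projection on $G\times\{0,1\}$, but $\xi(f)$ is the second projection. So $\xi$ is not uniformly continuous.
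\end{proof}

\section{Hardness from promise problems}\label{sec:promise}

For structures $\sS,\sT$ in the same signature, let $\Pol(\sS,\sT)$ be the set of homomorphisms from finite powers of $\sS$ to $\sT$. It is closed under minors.

\begin{definition}\label{def:selection}
Let $\mathscr M$ be a set of functions closed under minors. A \emph{bounded selection} for $\mathscr M$ consists of integers $d,\ell\geq1$ and, for each $f\in\mathscr M$, a set $I(f)$ of at most $d$ elements of its index set, subject to the following condition. Whenever $f_0,\dots,f_\ell\in\mathscr M$ and $f_j=f_{j-1}^{\rho_j}$ for all $j\in[\ell]$, there are $0\leq i<j\leq\ell$ such that
\[
  (\rho_j\circ\dots\circ\rho_{i+1})\bigl(I(f_i)\bigr)\cap I(f_j)\neq\emptyset .
\]
\end{definition}

In the terminology of Barto and Kozik~\cite{BK}, this is a $(d,\ell)$-minion homomorphism to $\proj$. If $\sS,\sT$ are finite templates with $\sS\to\sT$, and $\Pol(\sS,\sT)$ has a bounded selection, then $\pcsp(\sS,\sT)$ is NP-hard~\cite{BWZ,BK}.

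By~\eqref{eq:star}, global h1~identities in a clone can be multiplied, which corresponds to parallel repetition. This step is not available for identities that hold only on a finite set, since the inner factors may leave that set. The use of the Hales--Jewett theorem below is modelled on Verbitsky's argument for parallel repetition~\cite{Ver}.

\begin{proposition}\label{prop:selection}
A clone which satisfies a finite non-trivial set of h1~identities has no bounded selection.
\end{proposition}

\begin{proof}
Introduce a new symbol for the common value of the two sides of each identity. This puts the set into the form
\[
  f_c^{\rho_c}=g_c\qquad(c\in\Gamma),
\]
where $\Gamma$ is finite. Symbols may repeat, but no symbol occurs both on the left and on the right. The new set is still non-trivial. Fix operations of the clone which satisfy it. Suppose that $d,\ell,I$ form a bounded selection, and fix an enumeration of each set $I(f)$.

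View a word $w\in(\Gamma^\ell)^N$ as an array of letters $w(m,n)\in\Gamma$, indexed by $(m,n)\in[\ell]\times[N]$. For $0\leq j\leq\ell$, let $P_j(w)$ be the star product, taken over $[\ell]\times[N]$ in a fixed order, whose factor at $(m,n)$ is
\[
  g_{w(m,n)}\quad\text{if }m\leq j,\qquad\qquad f_{w(m,n)}\quad\text{if }m>j.
\]
By~\eqref{eq:star}, $P_j(w)$ is the minor of $P_{j-1}(w)$ along the map which applies $\rho_{w(j,n)}$ in each position $(j,n)$ and is the identity in all other positions.

For this chain of minors, Definition~\ref{def:selection} gives $i<j$ and $a,b\in[d]$ such that the composite map sends the $a$-th element of $I(P_i(w))$ to the $b$-th element of $I(P_j(w))$. Colour $w$ by one such quadruple $(i,j,a,b)$. The number of colours does not depend on $N$. So for a suitable $N$, Theorem~\ref{thm:HJ} gives a monochromatic line over the alphabet $\Gamma^\ell$. Let $(i,j,a,b)$ be its colour, and let $n$ belong to its active set.

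Fix $c_0\in\Gamma$. For $c\in\Gamma$, let $v^c$ be the word on the line whose active letter has $c$ in coordinate $j$ and $c_0$ in all other coordinates. The arrays $v^c$ differ only in row $j$. Since $i<j$, the operation $P_i(v^c)$ depends on $c$ only through the symbol $f_c$. Likewise, $P_j(v^c)$ depends on $c$ only through the symbol $g_c$. We may therefore define
\begin{align*}
  \xi(f_c)&=\text{the $(j,n)$-component of the $a$-th element of }I(P_i(v^c)),\\
  \xi(g_c)&=\text{the $(j,n)$-component of the $b$-th element of }I(P_j(v^c)).
\end{align*}
This assigns to each symbol an element of its index set. The composite map from the index set of $P_i(v^c)$ to that of $P_j(v^c)$ acts on the $(j,n)$-component as $\rho_c$. Hence $\rho_c(\xi(f_c))=\xi(g_c)$ for all $c\in\Gamma$. So the set of identities is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:promise}]
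Let $\iota\colon\sS\to\sA'$ and $\kappa\colon\sA'\to\sT$ be homomorphisms. For $f\in\Pol(\sA)$, let $f'$ be its componentwise action on $\sA'$, and define $\xi(f)(a)=\kappa(f'(\iota\circ a))$. Then $\xi$ is a minion homomorphism from $\Pol(\sA)$ to $\Pol(\sS,\sT)$.

If $I$ is a bounded selection for $\Pol(\sS,\sT)$, then $f\mapsto I(\xi(f))$ is one for $\Pol(\sA)$. By Lemma~\ref{lem:nontrivial} and Proposition~\ref{prop:selection}, $\sA$ satisfies none of the sets $\Spl_k$. By Theorem~\ref{thm:main}, it pp-constructs $K_3$.
\end{proof}

\end{document}
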